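\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\EE}{\mathbb E}\newcommand{\MM}{\mathbb M}\newcommand{\VV}{\mathbb V}
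\newcommand{\TT}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\sW}{\mathsf W}\newcommand{\sD}{\mathsf D}\newcommand{\sB}{\mathsf B}
\newcommand{\one}{\mathbf 1}\newcommand{\id}{\mathrm{id}}\newcommand{\op}{\mathrm{op}}
\newcommand{\Cat}{\mathrm{Cat}}\newcommand{\Cattwo}{\Cat_{(\infty,2)}}
\newcommand{\Kb}{\mathbf K^b}\newcommand{\Kbloc}{\mathbf K^b_{\mathrm{loc}}}
\newcommand{\Sbim}{\mathrm{Sbim}}\newcommand{\Sk}{\mathbf{Sk}}\newcommand{\OS}{\mathrm{OS}}
\newcommand{\stk}{\mathrm{st}_k^{B\Z}}\newcommand{\addk}{\mathrm{add}_k^{B\Z}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm L}}
\newcommand{\coev}{\mathrm{coev}}\newcommand{\capp}{\mathrm{cap}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Conv}{Conv}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\RMod}{RMod}
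\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Duals for Soergel bimodules]{Duals for the braided monoidal
$(\infty,2)$-category of Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu, Mazel-Gee, Reutter, Stroppel and Wedrich organized complexes of type A Soergel
bimodules into an $\EE_2$-monoidal $(\infty,2)$-category. It has no duals, so it sees
braids but not links. We embed it into an $\EE_2$-monoidal $(\infty,2)$-category in which
every object has a dual, and which categorifies the HOMFLYPT skein category. It follows that
triply graded Khovanov--Rozansky homology extends to an $\EE_2$-monoidal functor on the
$\infty$-category of framed tangles, and that presheaves on the new category form a
$3$-dualizable $\EE_2$-algebra.

The proof rests on a general theorem. If an $\EE_2$-monoidal $(\infty,2)$-category has
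partial traces that are given by right adjoints and satisfy the two Markov moves, then it
embeds fully faithfully, and universally, into one with duals. The hypotheses are
properties, so no coherence data has to be supplied.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The Hecke algebras $H_n$ form a braided monoidal category $H$ whose morphisms are linear
combinations of braids. Links appear only after $H$ is enlarged to the HOMFLYPT skein
category $\OS$ \cite{Tur,Bru}. This category has strands running in both directions, has
cups and caps, and contains $H$ as a full subcategory. Tangle invariants and skein theories
of $3$-manifolds are built from $\OS$, because they need duals.

Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMRSW} categorified $H$. Let $\stk$ be
the $\infty$-category of small, idempotent-complete, $k$-linear stable $\infty$-categories
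with a $\Z$-action. They construct an $\EE_2$-algebra $\Kbloc(\Sbim)$ in the
$\infty$-category $\Cat[\stk]$ of $\stk$-enriched $\infty$-categories. Its objects are the
natural numbers, its $1$-morphisms are complexes of Soergel bimodules, and it is braided by
Rouquier complexes. Their stated goals are homotopy-coherent link homology and topological
field theories. For both, one needs duals, and $\Kbloc(\Sbim)$ has none: all $1$-morphisms
between distinct objects are zero.

There is an evident way to try to add them. One takes diagonal bimodules as cups and caps,
and rotates Rouquier complexes. This fails, because the rotated crossings violate the second
Reidemeister move \cite{Abe}. In this paper we construct the duals differently, and obtain a
categorification of $\OS$ with all of its higher coherences. Throughout, $k$ is a field of
characteristic zero.

\subsection{Duality theorem}
Let $\cD$ be the symmetric monoidal Morita $(\infty,2)$-category of the graded algebras
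$R_n=k[x_1,\dots,x_n]$ and all derived graded bimodules. The fiber functor of \cite{LMRSW}
takes values in $\cD$.

\begin{maintheorem}[\S\ref{sec:proofA}]\label{thm:A}
There is a morphism $\iota\colon\Kbloc(\Sbim)\to\Sk$ of $\EE_2$-algebras in $\Cat[\stk]$
with the following properties, where $X=\iota(1)$.
\begin{enumerate}
\item Every object of $\Sk$ has a dual, and is equivalent to some
$X^{\otimes m}\otimes (X^\vee)^{\otimes n}$.
\item The functors induced by $\iota$ on hom-categories are fully faithful.
\item The fiber functor extends to a morphism of $\EE_2$-algebras $\Sk\to\cD$.
\item Taking Grothendieck groups of the hom-categories of $\Sk$, and adjoining a square
root to the ground ring, gives the HOMFLYPT skein category $\OS$.
\item The closure in $\Sk$ of a braid computes the triply graded Khovanov--Rozansky homology
\cite{KR,Kho} of the resulting link.
\end{enumerate}
\end{maintheorem}

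Let $\mathrm{Bord}_1^{\mathrm{fr}}(\R^2)$ be the $\EE_2$-monoidal $\infty$-category of
framed tangles of Ayala and Francis \cite{AF}. Its mapping spaces are the moduli spaces of
tangles in $\R^2\times[0,1]$ with a nullhomotopy of their Gauss map.

\begin{maincor}[\S\ref{sec:links}]\label{cor:B}
There is a unique $\EE_2$-monoidal functor $Z\colon\mathrm{Bord}_1^{\mathrm{fr}}(\R^2)\to\Sk$
that sends the point to $X$. It induces a functor from the space of framed links in $\R^3$
to the $\infty$-category of complexes of bigraded vector spaces. The homology of the value
on a link is its triply graded homology, up to an overall shift.
\end{maincor}

So HOMFLYPT homology is local, and is coherent under families of isotopies of every
dimension. Uniqueness always means that a space of choices is contractible. The second
consequence concerns field theories.

\begin{maincor}[\S\ref{sec:dualizable}]\label{cor:C}
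The $\EE_2$-algebra of $\stk$-enriched presheaves on $\Sk$ is $3$-dualizable in the Morita
category of $\EE_2$-algebras in $\Mod_{\stk}(\PrL)$.
\end{maincor}

Granting the cobordism hypothesis \cite{Lur}, this gives a fully extended framed field
theory that assigns a $k$-linear stable $\infty$-category to each closed $3$-manifold. These
are the kinds of values that a $5$-dimensional theory takes in dimensions up to three.

\subsection{Extension theorem}
We deduce Theorem~\ref{thm:A} from a result that does not mention Soergel bimodules. We
write tensor products by juxtaposition, so that $fB=f\otimes\id_B$, and we write $\beta$ for
the braiding.

\begin{definition}\label{def:markov}
An $\EE_2$-monoidal $(\infty,2)$-category $\cC$ \emph{has Markov traces} if the following
hold for every object $B$.
\begin{enumerate}[label=(M\arabic*)]
\item Each functor $\cC(A,A')\to\cC(AB,A'B)$, $f\mapsto fB$, has a right adjoint $\Tr^B$.
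\item The canonical maps
\[
g\circ\Tr^B(f)\circ h\to\Tr^B(gB\circ f\circ hB),\qquad E\Tr^B(f)\to\Tr^B(Ef)
\]
are equivalences, for all $1$-morphisms $f,g,h$ and objects $E$.
\item The $1$-morphisms $\theta_B^{\pm}=\Tr^B(\beta_{B,B}^{\pm1})\colon B\to B$ are
equivalences.
\end{enumerate}
\end{definition}

\begin{maintheorem}[\S\S\ref{sec:proofD}--\ref{sec:linear}]\label{thm:D}
Let $\cC$ have Markov traces. There is an $\EE_2$-monoidal functor $j\colon\cC\to\Int(\cC)$
that is an equivalence on hom-categories and has the following properties.
\begin{enumerate}
\item Every object of $\Int(\cC)$ has a dual, and has the form $AB^\vee$ with $A,B\in\cC$.
For $B\in\cC$, the coevaluation $\one\to BB^\vee$ has a right adjoint, and
\begin{equation}\label{eq:traceformula}
\Tr^B(f)\simeq (A'\,\coev^R)\circ (fB^\vee)\circ (A\,\coev).
\end{equation}
\item Let $F\colon\cC\to\cC'$ be $\EE_2$-monoidal. Suppose that each $F(B)$ has a dual, that
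its coevaluation has a right adjoint, and that $F$ commutes with the right adjoints $\Tr^B$.
Then $F$ extends uniquely along $j$.
\item If $\cC$ is an $\EE_2$-algebra in $\Cat[\stk]$, then so is $\Int(\cC)$, and $j$ is a
morphism of such. The same holds for the extension in \textup{(2)} if it holds for $F$.
\end{enumerate}
\end{maintheorem}

Together with \cite{AF}, this plays the role of a homotopy-coherent Markov theorem: the two
conditions (M3) suffice to pass from braids to the spaces of all framed tangles.

\subsection{Context and proof outline}

\subsubsection{HOMFLYPT homology beyond braids}
Khovanov and Rozansky \cite{KR} defined their homology on braid closures only. Abel
\cite{Abe} showed that their complex is not an invariant of general diagrams. Borodzik and
Malashchuk \cite{BM} showed that any two knots have diagrams on which it has the same
homology.

The closest earlier work is that of Ballinger and Conners \cite{BC}, who recently extended
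the homology to oriented tangles. They use a Markov theorem for partially closed braids, and
assign to a tangle a complex and a gluing functor, each well defined up to isomorphism. Their
main algebraic input, the exchange move, is the counterpart of our condition (T3) below.
Theorem~\ref{thm:A} and Corollary~\ref{cor:B} go beyond isomorphism classes. They provide
the braided monoidal $(\infty,2)$-category in which the tangle invariants live, and the
action of all isotopies and higher isotopies. Our proof does not use \cite{BC}. Stroppel and
Wedrich \cite{SW} have described the braiding of \cite{LMRSW} explicitly, again for braids.

\subsubsection{Traces as adjoints}
Joyal, Street and Verity \cite{JSV} embed an ordinary traced balanced category into a ribbon
category. We use their formulas for objects, morphisms and composition, and their name
$\Int$. They verify the axioms one at a time, which cannot be done for an $\EE_2$-structure on
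an $(\infty,2)$-category. We instead use the observation of Hogancamp \cite{Hog} that partial
Hochschild cohomology is right adjoint to adding a strand. An adjoint carries its coherences
with it.

\subsubsection{Convolution and units}
We rewrite the composition of \cite{JSV} as $p_{02*}(p_{12}^*g\circ p_{01}^*f)$, the formula
that composes kernels in a six-functor formalism \cite{HM}. The pullbacks insert strands.
They form a semicosimplicial object, of the kind that braids are known to produce
\cite{EGK}. There are no diagonal maps, so at first we obtain a category without identities.
Having identities is a property \cite{Har,Hau}, and it follows from one of the Markov moves.

\subsubsection{The braiding by localization}
Convolution produces $\Int(\cC)$ only as a $\cC$-module. Using the other Markov move, we show
that this module is a localization of the unit in the monoidal $\infty$-category of
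$\cC$-modules. The $\EE_2$-structure is then the one on the endomorphisms of the localized
unit.

\subsubsection{Limits of the result}
The caps of $\Sk$ have no right adjoints, because the homology of the unknot is
infinite-dimensional. Accordingly, we do not construct invariants of $4$-manifolds. We also
do not discuss descent from framed to unframed tangles, and we do not compute the categories
assigned to $3$-manifolds.

\subsection{Organization of the paper}
Section~\ref{sec:conv} constructs convolution $(\infty,2)$-categories.
Section~\ref{sec:modules} introduces traced and rigid modules, and contains the calculations
with braids. Section~\ref{sec:int} proves Theorem~\ref{thm:D}. Section~\ref{sec:soergel}
enlarges the hom-categories of $\Kbloc(\Sbim)$ so that it has Markov traces.
Section~\ref{sec:main} proves Theorem~\ref{thm:A} and its corollaries.

\section{Convolution $(\infty,2)$-categories}\label{sec:conv}

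We regard an $(\infty,2)$-category $\cN$ as a complete Segal object $[p]\mapsto\cN[p]$ in
$\Cat_\infty$ for which $\cN[0]$ is a space. Completion of Segal objects preserves finite
products and does not change hom-categories. A functor is \emph{fully faithful} if it is an
equivalence on hom-categories. The category $h_1\cN$ has as morphisms the equivalence classes
of $1$-morphisms.

Suppose that two parallel functors in a commuting square have right adjoints. Passing to these
adjoints gives a transformation, the \emph{mate} of the square. Mates are compatible with
pasting. If all four functors have right adjoints, then the mate of the mate is an
equivalence.

\subsection{Diagrams indexed by words}
Fix a set of letters. Let $\sW$ be the category of finite words, with the injections that
preserve order and letters as morphisms. Concatenation makes $\sW$ monoidal, and the empty
word $\emptyset$ is initial. For a diagram $\cN_\bullet\colon\sW\to\Cattwo$ and
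$\phi\colon v\to w$, we write $\phi^*\colon\cN_v\to\cN_w$ for the induced functor. We often
omit $\phi^*$ from the notation.

\begin{definition}
The diagram $\cN_\bullet$ is \emph{adjointable} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item Each $\phi^*\colon\cN_v(N,N')\to\cN_w(N,N')$ has a right adjoint $\phi_*$.
\item The maps $g\circ\phi_*(f)\circ h\to\phi_*(\phi^*g\circ f\circ\phi^*h)$ are equivalences.
\item If two subwords $v_1,v_2$ cover $w$, then the square of hom-categories indexed by
$v_1\cap v_2$, $v_1$, $v_2$ and $w$ has invertible mates.
\end{enumerate}
A map of such diagrams is \emph{adjointable} if it commutes with all $\phi_*$, in the sense
that the mates are invertible.
\end{definition}

\begin{observation}\label{obs:parameter}
Let $\cE$ be a constant diagram. A map of adjointable diagrams
$\cN_\bullet\times\cE\to\cN'_\bullet$ is adjointable if its restriction to each object of
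$\cE$ is. Indeed, we have $(f,e)\simeq\phi^*(\id,e)\circ(f,\id)$, and (C2) holds on both sides.
\end{observation}

\subsection{Convolution}
A \emph{non-unital $(\infty,2)$-category} is a semisimplicial Segal object in $\Cat_\infty$
whose value at $[0]$ is a space.

\begin{prop}\label{prop:conv}
An adjointable diagram determines a non-unital $(\infty,2)$-category $\Conv(\cN_\bullet)$.
Its objects are the pairs $(N,w)$ with $N\in\cN_w$, and its hom-categories are
\[
\Conv(\cN_\bullet)\big((N_0,w_0),(N_1,w_1)\big)=\cN_{w_0w_1}(N_0,N_1).
\]
Writing $p_{ab}\colon w_aw_b\to w_0w_1w_2$ for the inclusions, its composition is
\[
g\star f=p_{02*}(p_{12}^*g\circ p_{01}^*f).
\]
It is functorial in adjointable maps, which act componentwise and commute with $p_{02*}$
through their mates. There is a natural fully faithful functor
$j\colon\cN_\emptyset\to\Conv(\cN_\bullet)$, $N\mapsto(N,\emptyset)$.
\end{prop}

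\begin{proof}
We first build a larger category, whose $1$-morphisms remember a word that has not yet been
pushed forward. We then localize it.

Step 1. Let $\sD_p$ be the category of tuples of words $d=(w_0,s_1,w_1,\dots,s_p,w_p)$. Its
morphisms fix the $w_i$ and are arbitrary morphisms of $\sW$ on the $s_i$. These categories
form a strict semisimplicial category: the outer faces delete $(w_0,s_1)$ or $(s_p,w_p)$, and
the inner faces concatenate $s_iw_is_{i+1}$. Let $\sD\to\Delta^\op_{\mathrm{inj}}$ be its
Grothendieck construction. For a morphism $d\to d'$ over $\alpha\colon[p']\to[p]$ we have
$w'_l=w_{\alpha(l)}$, and the morphism consists of embeddings into $s'_l$ of the part of $d$
strictly between $w_{\alpha(l-1)}$ and $w_{\alpha(l)}$.

For $v\in\sW$, let $\Gamma(d)(v)$ be the following quiver. Its vertices are the pairs
$(i,w_i\to v)$. Each $\psi\colon w_{i-1}s_iw_i\to v$ gives an arrow $(i,\psi)$ from
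$(i-1,\psi|w_{i-1})$ to $(i,\psi|w_i)$. Let $U(d)(v)$ be the nerve of the free category on
this quiver. A morphism $d\to d'$ induces a map $U(d')\to U(d)$. It sends a vertex $(l,\psi)$
to $(\alpha(l),\psi)$, and an arrow $(l,\psi)$ to the composite of the arrows
$(i,\psi|w_{i-1}s_iw_i)$ for $\alpha(l-1)<i\leq\alpha(l)$. This is strictly functorial in $d$
and $v$.

Step 2. Let $\Phi(d)$ be the $\infty$-category of maps $U(d)\to\cN_\bullet$ in
$\Fun(\sW\times\Delta^\op,\Cat_\infty)$. This defines a functor
$\Phi\colon\sD\to\Cat_\infty$. The inclusion of a quiver into the nerve of its free category
is inner anodyne, so we may replace $U(d)$ by $\Gamma(d)$ when computing $\Phi(d)$. The diagram
$\Gamma(d)$ is obtained from the representables $\sW(w_i,-)$ by attaching the cells
$\sW(w_{i-1}s_iw_i,-)\times\Delta^1$. Hence $\Phi(d)$ is the $\infty$-category of tuples
\[
N_i\in\cN_{w_i}[0]\quad(0\le i\le p),\qquad
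f_i\in\cN_{w_{i-1}s_iw_i}(N_{i-1},N_i)\quad(1\le i\le p).
\]
Compose the coCartesian unstraightening of $\Phi$ with $\sD\to\Delta^\op_{\mathrm{inj}}$, and
straighten. The result $Q$ is a non-unital $(\infty,2)$-category, by the description of
$\Phi(d)$. Its objects are the pairs $(N,w)$. Its hom-categories are the unstraightenings of
the functors $s\mapsto\cN_{w_0sw_1}(N_0,N_1)$ on $\sW$. Its composition sends $(s,f)$ and
$(s',g)$ to $(sw_1s',g\circ f)$.

Step 3. In each hom-category of $Q$, the fiber over $s=\emptyset$ is a full subcategory. Its
inclusion has the right adjoint $r(s,f)=\phi_*f$, where $\phi\colon w_0w_1\to w_0sw_1$. Since
$Q[0]$ is a space, these functors assemble to a coreflection of $Q[p]$. Let $W_p$ be the class
of morphisms that it inverts. The coreflection exhibits its target as $Q[p][W_p^{-1}]$.

We claim that the face maps preserve these classes. By the Segal condition and the
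two-out-of-three property, it suffices to compose a counit $(\emptyset,\phi_*f)\to(s,f)$ with
a fixed $1$-morphism $(s',g)$ on either side. On one side this gives
\[
(w_1s',\,g\circ\phi_*f)\longrightarrow(sw_1s',\,g\circ f).
\]
We may compute $r$ by first pushing forward along
$\phi'\colon w_0w_1s'w_2\to w_0sw_1s'w_2$. So it suffices that
$g\circ\phi_*f\to\phi'_*(g\circ f)$ is an equivalence. This map is the composite of a map in
(C3) and a map in (C2). The other side is symmetric.

Set $\Conv(\cN_\bullet)[p]=Q[p][W_p^{-1}]$. It has the stated hom-categories and composition,
and it satisfies the Segal condition. The object $Q$ is functorial in all maps of diagrams,
and adjointable maps preserve the classes $W_p$. Finally, if all words in $d$ are empty, then
$U(d)$ is constant at $\Delta^p$ and $\Phi(d)=\cN_\emptyset[p]$. This defines $j$.
\end{proof}

\subsection{Units}
Call a $1$-morphism of a non-unital $(\infty,2)$-category \emph{invertible} if composition
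with it on either side is an equivalence of hom-categories.

\begin{definition}
An adjointable diagram is \emph{unital} if each object of $\Conv(\cN_\bullet)$ has an
invertible endomorphism. An adjointable map is \emph{unital} if, for each object, it sends
some invertible endomorphism to an invertible one.
\end{definition}

\begin{prop}\label{prop:units}
On unital diagrams and unital maps, the functor $\Conv$ and the transformation $j$ lift to
Segal objects with identities. After completion they take values in $\Cattwo$.
\end{prop}

\begin{proof}
Let $Q=\Conv(\cN_\bullet)$. A \emph{quasi-unit} is a family of endomorphisms
$u\colon Q[0]\to Q[1]$ such that composition with $u$ on either side is equivalent to the
identity of $Q[1]$ over $Q[0]^2$. By \cite[\S4]{Hau}, Segal objects are equivalent to the
semisimplicial Segal objects that admit a quasi-unit, with the maps that preserve quasi-units.

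Let $i$ be an invertible endomorphism of $Y$, and choose $u$ with $i\star u\simeq i$.
Cancelling $i$ shows that $u\star-$ and $-\star u$ are equivalent to identity functors. Let
$I_Y$ be the space of invertible endomorphisms $e$ of $Y$ with an equivalence
$e\star e\simeq e$. Naturally in $e$, such an equivalence is the same as one
$e\star e\simeq e\star u$, and hence as one $e\simeq u$. So $I_Y$ is contractible.

The spaces $I_Y$ therefore have a section $u$ over $Q[0]$. Composition with $u$ is an
autoequivalence of $Q[1]$ over $Q[0]^2$ that is equivalent to its own square, and hence to the
identity. So $u$ is a quasi-unit. If a map $F$ sends $i$ to an invertible endomorphism, then
$F(u)$ is invertible too, since $F(i)\star F(u)\simeq F(i)$. Thus $F$ maps $I_Y$ to $I_{FY}$
and preserves quasi-units. The same applies to $j$, because the identities of $\cN_\emptyset$
are units for $\star$.
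\end{proof}

\begin{observation}\label{obs:products}
For a constant diagram $\cE$, convolution is composition in $\cE$, and
$j\colon\cE\to\Conv(\cE)$ is an equivalence. For unital $\cN_\bullet$, the functor
$\Conv(\cN_\bullet\times\cE)\to\Conv(\cN_\bullet)\times\cE$ is then fully faithful and
surjective, and hence an equivalence.
\end{observation}

\section{Traced and rigid modules}\label{sec:modules}

To keep track of linear structures, we fix a commutative algebra $\cR$ in $\Cattwo$ and put
$\VV=\Mod_\cR(\Cattwo)$. Until \S\ref{sec:linear} the reader may take $\cR$ to be a point. Let
$\cC$ be an $\EE_2$-algebra in $\VV$. \emph{Module} means right $\cC$-module, and
\emph{linear} means $\cC$-linear.

\subsection{The monoidal $\infty$-category of modules}\label{sec:M}
We use the following facts from \cite[\S4.8.5]{HA}. The assignment
$\cC\mapsto\RMod_\cC(\VV)$ is a fully faithful functor from $\EE_2$-algebras in $\VV$ to
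algebras in $\Mod_\VV(\PrL)$. Its right adjoint takes endomorphisms of the unit. In
particular,
\[
\MM=\RMod_\cC(\VV)\simeq\RMod_\cC(\Cattwo)
\]
is presentably monoidal with unit $\cC$.

An object $B\in\cC$ gives an endomorphism $l_B$ of this unit. So it gives a linear endofunctor
$\cN\otimes l_B$ of every module $\cN$, with underlying functor $N\mapsto NB$. The interchange
square for $\cN\otimes l_B\otimes l_E$ is an equivalence $NBE\to NEB$. It is also the
equivalence by which the linear functor $\cN\otimes l_B$ commutes with the action of $E$. It
is induced by the braiding of $\cC$ or by its reverse. We fix the convention that it is
$N\beta_{B,E}$. Definition~\ref{def:markov} does not depend on this choice.

\subsection{Traced modules}
Suppose that the functors $f\mapsto fB$ have right adjoints $\Tr^B$ in two modules. Let $F$ be
a functor between the modules with a natural equivalence $F(NB)\simeq F(N)B$. We say that $F$
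\emph{preserves traces} if the mates $F\Tr^B\to\Tr^BF$ are equivalences.

\begin{definition}
A module $\cN$ is \emph{traced} if the following hold for all $B,E\in\cC$.
\begin{enumerate}[label=(T\arabic*)]
\item Each functor $\cN(N,N')\to\cN(NB,N'B)$ has a right adjoint $\Tr^B$, and the maps
$g\circ\Tr^B(f)\circ h\to\Tr^B(gB\circ f\circ hB)$ are equivalences.
\item For each $N\in\cN$, the linear functor $\cC\to\cN$, $A\mapsto NA$, preserves traces.
\item The functor $N\mapsto NE$ preserves traces for both choices
$\gamma\in\{\beta_{B,E},\beta_{E,B}^{-1}\}$ of an equivalence $BE\to EB$. That is, the mates
$\Tr^B(f)E\to\Tr^B(N'\gamma\circ fE\circ N\gamma^{-1})$ are equivalences.
\end{enumerate}
\end{definition}

\begin{observation}\label{obs:traces}
Uniqueness of adjoints gives $\Tr^{EB}\simeq\Tr^E\Tr^B$. It also gives
$\Tr^B(N'\phi\circ f\circ N\phi^{-1})\simeq\Tr^B(f)$ for every equivalence $\phi\colon B\to B$.
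\end{observation}

\begin{example}\label{ex:Ctraced}
If $\cC$ satisfies (M1) and (M2), it is a traced module over itself. Conditions (T1) and (T2)
are the hypotheses. The braiding, or its reverse, identifies $N\mapsto NE$ with
$N\mapsto EN$, and by the hexagon axiom it identifies $\gamma$ with the associator. So (T3)
follows from (T2).
\end{example}

\begin{lemma}\label{lem:cable}
Let $\cC$ satisfy \textup{(M1)} and \textup{(M2)}, and let $\theta_B^\pm$ be equivalences. For
each $E$ and each sign there are equivalences $b\colon EB\to BE$ and $a\colon BE\to EB$ with
\[
\Tr^B(\beta_{EB,EB}^{\pm1})\simeq aE\circ B\beta_{E,E}^{\pm1}\circ bE.
\]
In particular, the objects satisfying \textup{(M3)} are closed under tensor products.
\end{lemma}

\begin{proof}
We have
$\beta_{EB,EB}\simeq E\beta_{E,B}B\circ(\beta_{E,E}\otimes\beta_{B,B})\circ E\beta_{B,E}B$.
By (M2), its trace over $B$ is
$E\beta_{E,B}\circ(\beta_{E,E}\otimes\theta_B^+)\circ E\beta_{B,E}$. By naturality of $\beta$
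and the braid relation, this has the stated form with $b=\beta_{E,B}$ and
$a=E\theta_B^+\circ\beta_{B,E}$. For the other sign, use the reverse braiding. Applying
$\Tr^E$ gives $\theta_{EB}^\pm\simeq a\circ B\theta_E^\pm\circ b$.
\end{proof}

From here to the end of Section~\ref{sec:int}, we assume that $\cC$ has Markov traces.

\begin{lemma}\label{lem:clasp}
Let $\cN$ be traced, let $M,M'\in\cN$ and $E\in\cC$, and put $\sigma=\beta_{E,E}$. The operations
\[
\Psi_\pm(h)=\Tr^E(M'\sigma^{\mp1}\circ hE\circ M\sigma^{\pm2})
\]
are bijections on the set of equivalence classes of $1$-morphisms $h\colon ME\to M'E$.
\end{lemma}

\begin{proof}
Number the factors $E$ by $1,2,3$ and omit identities. Write $\sigma_1,\sigma_2$ for the braid
generators. Write $\Tr_l$ for the trace over the $l$-th factor, and $\theta_l^\pm$ for
$\theta_E^\pm$ on that factor. By (T3) we have
$\Tr_2(x)E\simeq\Tr_3(\sigma_2^{-1}x\sigma_2)$. Hence
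\begin{align*}
\Psi_-\Psi_+(h)
&\simeq\Tr_2\Tr_3(\sigma_1\sigma_2^{-1}\sigma_1^{-1}\,h\,\sigma_1^2\sigma_2\sigma_1^{-2})\\
&\simeq\Tr_2\Tr_3(\sigma_2^{-1}\sigma_1^{-1}\,h\,\sigma_1^{-2}\sigma_2\sigma_1^2\sigma_2).
\end{align*}
Here we used that $\sigma_1\sigma_2^{-1}\sigma_1^{-1}=\sigma_2^{-1}\sigma_1^{-1}\sigma_2$,
that $\sigma_2$ commutes with $h$, and that $\sigma_2\sigma_1^2\sigma_2$ commutes with
$\sigma_1$. Observation~\ref{obs:traces} removes the outer conjugation by $\sigma_2$. Then
(T1), (T2) and naturality of the braiding give
\[
\Psi_-\Psi_+(h)\simeq\Tr_2(\sigma_1^{-1}h\,\sigma_1^{-2}\theta_2^+\sigma_1^2)
\simeq\Tr_2(\theta_1^+\sigma_1^{-1}h)\simeq\theta_1^+\theta_1^-h.
\]
Reversing the braiding gives $\Psi_+\Psi_-(h)\simeq\theta_1^-\theta_1^+h$. Both composites are
bijections by (M3).
\end{proof}

\subsection{Rigid modules}
Suppose that $N\mapsto NB$ has a right adjoint $N\mapsto N\bar B$. By this we mean that there
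are counits $\epsilon_N\colon N\bar BB\to N$ that induce equivalences
$\cN(M,N\bar B)\to\cN(MB,N)$. We write endofunctors of $h_1\cN$ as words acting on the right,
so that the unit and counit are $\eta\colon\one\to B\bar B$ and $\epsilon\colon\bar BB\to\one$.
Put $\sigma=\beta_{B,B}$. The \emph{rotated crossings} $\tau_\pm\colon\bar BB\to B\bar B$ are
determined by
\begin{equation}\label{eq:tau}
B\epsilon\circ\tau_\pm B=\epsilon B\circ\bar B\sigma^{\pm1}.
\end{equation}

\begin{definition}
A module is \emph{rigid} if, for every $B$, the functor $N\mapsto NB$ has a right adjoint and
both rotated crossings are invertible.
\end{definition}

\begin{example}\label{ex:duals}
Let $F\colon\cC\to\cC'$ be as in Theorem~\ref{thm:D}(2), and let $\cN$ be a $\cC'$-module. We
suppress $F$. Then $\cN$ is rigid over $\cC$: we have $N\bar B=NB^\vee$, and the $\tau_\pm$ are
the two braidings of $B^\vee$ with $B$. Under duality, $f\mapsto fB$ becomes composition with
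$N'\coev$. So it has the right adjoint \eqref{eq:traceformula}. The interchange law gives
(T1), and (T2) holds because $F$ preserves traces.
\end{example}

The first half of the next proof is the Whitney trick, in the algebraic form familiar from
\cite{JS}.

\begin{lemma}\label{lem:whitney}
Let $F\colon\cN\to\cN'$ be a functor between rigid modules. Suppose given a natural
equivalence $F(NB)\simeq F(N)B$ under which $F(N\sigma)\simeq F(N)\sigma$. Then the adjunct
$\gamma_N\colon F(N\bar B)\to F(N)\bar B$ of $F(\epsilon_N)$ is an equivalence.
\end{lemma}

\begin{proof}
We work in homotopy categories. Put $\eta'=\tau_+^{-1}\eta$ and
$\epsilon'=\epsilon\tau_-^{-1}$. We first show that
$z=\bar B\epsilon'\circ\eta'\bar B$ is the identity of $\bar B$.

For a word $P$ in $B$ and $\bar B$, define $c_P\colon PB\to BP$ by $c_B=\sigma$,
$c_{\bar B}=\tau_-$ and $c_{PP'}=c_PP'\circ Pc_{P'}$. Say that $x\colon P\to P'$ \emph{slides} if
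$c_{P'}\circ xB=Bx\circ c_P$. The map $\sigma$ slides by the braid relation. The maps
$\epsilon$ and $\eta$ slide by \eqref{eq:tau} and the triangle identities. Sliding maps are
closed under whiskering, composition and inversion. So $\tau_-$ slides, and then so does
$\epsilon'$. The latter means that $\epsilon'B=B\epsilon'\circ\sigma\bar B\circ B\tau_-$. Using
this and \eqref{eq:tau}, we find
\begin{align*}
\epsilon\circ zB
&=\epsilon'\circ\epsilon B\bar B\circ\bar B\sigma\bar B\circ\eta'B\bar B\circ\tau_-\\
&=\epsilon'\circ B\epsilon\bar B\circ(\tau_+\eta')B\bar B\circ\tau_-
=\epsilon'\circ\tau_-=\epsilon .
\end{align*}
Thus $z=\id$.

The transformation $\gamma$ intertwines the counits and the units of $\cN$ and $\cN'$. Since
$F$ respects $\sigma$, it also intertwines the rotated crossings. Therefore
\[
\gamma_NB\circ F(\eta'_N)=\eta'_{FN},\qquad
\epsilon'_{FN}\circ\gamma_{NB}=F(\epsilon'_N).
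\]
Put $\gamma'_N=\epsilon'_{F(N\bar B)}\circ F(\eta'_N)\bar B$. Naturality of $\epsilon'$ and the
first equation give $\gamma_N\gamma'_N=z_{FN}=\id$. Naturality of $\gamma$ and the second
equation give $\gamma'_N\gamma_N=F(z_N)=\id$.
\end{proof}

\begin{lemma}\label{lem:automatic}
Let $\cN$ and $\cN'$ be rigid modules that satisfy \textup{(T1)}.
\begin{enumerate}
\item Each $1$-morphism $\eta_N\colon N\to NB\bar B$ has a right adjoint.
\item Every functor as in Lemma~\ref{lem:whitney} preserves traces. In particular, every linear
functor $\cN\to\cN'$ does, and $\cN$ satisfies \textup{(T3)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence $\cN(M,NB\bar B)\simeq\cN(MB,NB)$ identifies $f\mapsto fB$ with
$\eta_N\circ-$. By (T1), these functors have right adjoints that commute with precomposition.
This is the usual criterion for $\eta_N$ to have a right adjoint $\eta_N^R$, and $\Tr^B$
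becomes $\eta_N^R\circ-$. By Lemma~\ref{lem:whitney}, $F$ carries $\eta_N$ and $\epsilon_{NB}$
to a unit and a counit in $\cN'$. It preserves the adjunction $\eta_N\dashv\eta_N^R$, as any
functor of $(\infty,2)$-categories does. So it preserves traces. The functors in (T3) respect
$\sigma$ by naturality of the braiding.
\end{proof}

\section{The Int construction}\label{sec:int}

\subsection{The module $\Int(\cN)$}
Take as letters a set of representatives for the objects of $\cC$. We use the same symbol for a
word and for its tensor product.

\begin{construction}
The category $\sW$ is the monoidal envelope of the planar operad whose colors are the letters,
with one nullary operation for each color and no other non-identity operations. So it is the
free monoidal $\infty$-category on a family of pointed objects. Let $\TT\colon\sW\to\MM$ be the
monoidal functor that sends $\emptyset\to B$ to $l_B\colon\cC\to\cC$. For a module $\cN$, put
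$\cN_w=\cN\otimes\TT_w$. This is a diagram of modules, each equivalent to $\cN$. Inserting a
letter $B$ acts by $N\mapsto NB$. By \S\ref{sec:M}, the square that inserts a letter $B$ and a
later letter $E$ commutes through $N\beta_{B,E}$.
\end{construction}

Let $\cN$ be traced. Every morphism of $\sW$ is a composite of insertions, and every square in
(C3) is pasted from squares of two insertions. So $\cN_\bullet$ is adjointable, by (T1) and
(T3). We define
\[
\Int(\cN)=\Conv(\cN_\bullet).
\]
For objects $Y_l=(N_l,B_l)$, a $1$-morphism $Y_0\to Y_1$ is a $1$-morphism
$f\colon N_0B_1\to N_1B_0$ of $\cN$. The action of $E$ on the module $\cN_{B_0B_1}$ sends it to
\begin{equation}\label{eq:action}
f\cdot E=N_1\beta_{B_0,E}\circ fE\circ N_0\beta_{B_1,E}^{-1}\colon N_0EB_1\to N_1EB_0 .
\end{equation}
For $g\colon Y_1\to Y_2$, the convolution formula reads
\begin{equation}\label{eq:star}
g\star f\simeq\Tr^{B_1}\big(N_2\beta_{B_0,B_1}^{-1}\circ gB_0\circ(f\cdot B_2)\big).
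\end{equation}

\begin{lemma}\label{lem:intmodule}
$\Int$ is a functor from traced modules and trace-preserving linear functors to $\MM$, and
$j\colon\cN\to\Int(\cN)$ is natural and linear. The action is $(N,B)\cdot E=(NE,B)$ on objects.
On hom-categories it is the action on $\cN_{B_0B_1}$.
\end{lemma}

\begin{proof}
For $Y=(N,B)$, let $i_Y\colon Y\to Y$ be given by $\id_{NB}$. From \eqref{eq:star}, (T1) and
(T2) we get natural equivalences
\[
g\star i_Y\simeq N_2\theta_B^-\circ g,\qquad i_Y\star f\simeq f\circ N_0\theta_B^-.
\]
So $i_Y$ is invertible by (M3), and $\cN_\bullet$ is unital. A trace-preserving linear functor
induces an adjointable map of diagrams. This map preserves the $i_Y$, so it is unital.

The action $\cN_\bullet\times\cC\to\cN_\bullet$ is adjointable by (T3) and
Observation~\ref{obs:parameter}. It is unital because $i_Y\cdot E\simeq i_{Y\cdot E}$. The
module structure is encoded by the simplicial object $[n]\mapsto\cN_\bullet\times\cC^n$ over
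$[n]\mapsto\cC^n$, and we have shown that all of its structure maps are unital. Now apply
Proposition~\ref{prop:units} and Observation~\ref{obs:products}.
\end{proof}

\subsection{$\Int(\cN)$ is rigid and traced}

\begin{prop}\label{prop:rigid}
For a traced module $\cN$, the module $\Int(\cN)$ is rigid, with $(N,B)\bar E=(N,EB)$.
\end{prop}

\begin{proof}
Step 1: the adjoint. Let $Y=(N,B)$. The hom-categories from $Y_0\cdot E$ to $Y$ and from $Y_0$
to $(N,EB)$ are both $\cN(N_0EB,NB_0)$. Let $\epsilon_Y\colon(N,EB)\cdot E\to Y$ be given by
$\id_{NEB}$. Since $(f\cdot E)\cdot B\simeq f\cdot EB$, formula \eqref{eq:star} gives
\begin{equation}\label{eq:counit}
\epsilon_Y\star(f\cdot E)\simeq i_{(N,EB)}\star f,
\end{equation}
naturally in $f\colon Y_0\to(N,EB)$. The right side is an equivalence as a functor of $f$, so
$\epsilon_Y$ is a counit.

Step 2: the rotated crossings. Put $\sigma=\beta_{E,E}$. The components of $\tau_\pm$ at $Y$
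are endomorphisms of $Y'=(NE,EB)$. By \eqref{eq:action} and the hexagon axiom,
$\epsilon_Y\cdot E$ is given by $N\sigma B$. The equivalence $Y\bar E\sigma^{\pm1}$ is the loop
$(N\sigma^{\pm1},EB)$ in the space of objects. Precomposition with it is transport along this
loop, that is, precomposition in $\cN$ with $N\sigma^{\pm1}B$. So \eqref{eq:tau} and
\eqref{eq:counit} give
\[
i_{Y'}\star\tau_-\simeq i_{Y'},\qquad i_{Y'}\star\tau_+\simeq m,
\]
where $m\colon Y'\to Y'$ is given by $N\sigma^2B$. It remains to show that $m$ is an
equivalence in $\Int(\cN)$.

Step 3. By the Yoneda lemma in $h_1\Int(\cN)$, it suffices that $g\mapsto g\star m$ is a
bijection on equivalence classes of $1$-morphisms $g\colon Y'\to(N',B')$. Such a $g$ is a
$1$-morphism $NEB'\to N'EB$ of $\cN$. Put $c=N\beta_{E,B'}$. By \eqref{eq:action} and
naturality of the braiding,
\[
m\cdot B'\simeq(c^{-1}E\circ NB'\sigma^2\circ cE)B.
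\]
Insert this into \eqref{eq:star} and write $\Tr^{EB}=\Tr^E\Tr^B$. The last factor $B$ is
involved only in $\beta^{-1}_{EB,EB}$. With $a,b$ as in Lemma~\ref{lem:cable}, we get
\begin{align*}
g\star m
&\simeq\Tr^E\big(N'aE\circ N'B\sigma^{-1}\circ N'bE\circ gE\circ
c^{-1}E\circ NB'\sigma^2\circ cE\big)\\
&\simeq N'a\circ\Psi_+(N'b\circ g\circ c^{-1})\circ c .
\end{align*}
This is a bijection by Lemma~\ref{lem:clasp}, applied with $M=NB'$ and $M'=N'B$.
\end{proof}

\begin{prop}\label{prop:traced}
For a traced module $\cN$, the module $\Int(\cN)$ is traced.
\end{prop}

\begin{proof}
On hom-categories, $E$ acts as it does on $\cN_{B_0B_1}\simeq\cN$. So this action has the right
adjoint $\Tr^E$. Convolution with a fixed $1$-morphism is a composite of three functors: a
pullback, composition with a fixed $1$-morphism in $\cN_{B_0B_1B_2}$, and $p_{02*}$. Each
commutes with the action of $E$, and we must show that the three mates are invertible. The
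first is invertible by (T3) for $\cN$, and the second by (T1) for $\cN$. The third is the mate
of the mate of the square formed by $p_{02}^*$ and the action of $E$. This proves (T1).

Let $u$ be the identity of $Y=(N,B)$, viewed as a $1$-morphism of $\cN_{BB}\simeq\cN$. The
functor $A\mapsto Y\cdot A$ sends $h\colon A\to A'$ to $uA'\circ NBh$, computed in the module
$\cN_{BB}$. So it preserves traces, by (T2) and (T1) for $\cN$. Finally, (T3) follows from
Proposition~\ref{prop:rigid} and Lemma~\ref{lem:automatic}.
\end{proof}

\begin{prop}\label{prop:local}
Let $\cN'$ be a rigid traced module and let $\cE\in\Cattwo$. Then restriction along $j$ is an
equivalence
\[
\Map_\MM(\cE\times\Int(\cC),\cN')\longrightarrow\Map_\MM(\cE\times\cC,\cN').
\]
\end{prop}

\begin{proof}
Let $\MM^{\mathrm{tr}}\subset\MM$ be the subcategory of traced modules and trace-preserving
functors. By Propositions~\ref{prop:rigid} and~\ref{prop:traced} and
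Lemma~\ref{lem:automatic}, $\Int$ is an endofunctor of $\MM^{\mathrm{tr}}$. The linear functor
$j$ preserves traces because it is fully faithful.

We have $(N,B)=j(N)\bar B$. If $\cN$ is rigid, this is $j(N\bar B)$ by
Lemma~\ref{lem:whitney}, and so $j_\cN$ is an equivalence. In particular $j_{\Int(\cN)}$ is an
equivalence for every traced $\cN$. Hence every object of $\Int\Int(\cN)$ has the form
\[
j\big(j(N)\bar B\big)\simeq jj(N)\bar B=(jN,B)=\Int(j)(N,B).
\]
So the fully faithful functor $\Int(j_\cN)$ is also an equivalence. By
\cite[Prop.~5.2.7.4]{HTT}, $\Int$ is a reflective localization of $\MM^{\mathrm{tr}}$ onto the
rigid traced modules, with unit $j$.

Apply this to $\cE\times\cC$, which is traced by Example~\ref{ex:Ctraced}. By
Observation~\ref{obs:products}, its localization is $\cE\times\Int(\cC)$. This proves the claim
for mapping spaces in $\MM^{\mathrm{tr}}$. These agree with the mapping spaces in $\MM$. On the
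left this is Lemma~\ref{lem:automatic}. On the right it follows from (T2) for $\cN'$ and the
argument of Observation~\ref{obs:parameter}.
\end{proof}

\subsection{Proof of the extension theorem}\label{sec:proofD}

\begin{proof}[Proof of Theorem~\ref{thm:D}\textup{(1)} and \textup{(2)}]
Step 1: the $\EE_2$-structure. Let $S$ be the strongly saturated class in $\MM$ generated by the
maps $\cE\times j_\cC$. It is of small generation, since it suffices to let $\cE$ run through a
set that generates $\Cattwo$ under colimits. Let $L\colon\MM\to\MM_S$ be the localization.

The free modules $\cE\times\cC$ generate $\MM$ under colimits. Tensoring with such a module on
either side is the functor $\cE\times-$, which preserves $S$. Hence tensoring with any module
on either side preserves $S$, and so does the action of $\VV$. It follows that $L$ is a
morphism of algebras in $\Mod_\VV(\PrL)$; see \cite[Prop.~2.2.1.9]{HA}.

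By Proposition~\ref{prop:local}, rigid traced modules are $S$-local. Thus $L\cC=\Int(\cC)$.
Taking endomorphisms of the units gives a morphism of $\EE_2$-algebras in $\VV$,
\[
\cC=\End_\MM(\cC)\longrightarrow\End_{\MM_S}(L\cC)\simeq\Hom_\MM(\cC,L\cC)=\Int(\cC),
\]
where $\Hom_\MM$ is the morphism object in $\VV$. Its underlying map of modules is $j$.

Step 2: duals. For $B\in\cC$ put $B^\vee=\one\bar B$. For every $Y\in\Int(\cC)$ the functor
$Y\otimes-$ is linear. By Lemma~\ref{lem:whitney}, $Y\epsilon_\one\colon YB^\vee B\to Y$ is
therefore a counit. This says that $\epsilon_\one$ is the evaluation of a duality. Its
coevaluation $\eta_\one$ has a right adjoint by Lemma~\ref{lem:automatic}, and
\eqref{eq:traceformula} follows as in Example~\ref{ex:duals}. Every object is
$(A,B)\simeq AB^\vee$. Duals in a braided category are two-sided, so all objects have duals.

Step 3: the universal property. Let $F\colon\cC\to\cC'$ be as in (2). By
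Example~\ref{ex:duals} and Lemma~\ref{lem:automatic}, every $\cC'$-module is rigid and traced,
and hence $S$-local. So base change $\MM\to\RMod_{\cC'}(\VV)$ inverts $S$. It therefore factors
uniquely through $L$ as a morphism of algebras in $\Mod_\VV(\PrL)$.

This applies in particular to $F=j$, so $\cN\otimes_\cC\Int(\cC)$ is local for every module
$\cN$. The map $\cN\to\cN\otimes_\cC\Int(\cC)$ lies in $S$, since it does so for free modules.
Thus $L$ is the monad $-\otimes_\cC\Int(\cC)$, and $\MM_S\simeq\RMod_{\Int(\cC)}(\VV)$.
Statement (2) now follows from the full faithfulness recalled in \S\ref{sec:M}.
\end{proof}

\subsection{Linear structures}\label{sec:linear}

\begin{lemma}\label{lem:linear}
Let $\cK$ be a symmetric monoidal $\infty$-category, with delooping $\mathrm B\cK$. There is a
symmetric monoidal equivalence
$\Mod_{\mathrm B\cK}(\Cattwo)\simeq\Cat[\Mod_\cK(\Cat_\infty)]$ that preserves underlying
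$(\infty,2)$-categories.
\end{lemma}

\begin{proof}
Applying $-\times\cK$ to hom-categories gives a symmetric monoidal functor
$G\colon\Cattwo\to\Cat[\Mod_\cK(\Cat_\infty)]$. Its right adjoint is conservative and sends
the unit to $\mathrm B\cK$. So $G$ induces a symmetric monoidal functor $G'$ on
$\Mod_{\mathrm B\cK}(\Cattwo)$ with a conservative right adjoint, and $G'(\cN)$ is the
realization of $G(\cN\times\mathrm B\cK^{\bullet})$. Present $\mathrm B\cK$ as a categorical
algebra with one object. The simplicial object then has a constant space of objects, so its
realization is computed on hom-categories; see \cite{GH}. There it is
$|\cN(x,y)\times\cK^{\bullet+1}|\simeq\cN(x,y)$. Hence the unit of the adjunction is an
equivalence, and so $G'$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}\textup{(3)}]
By \cite[\S\S4.2--4.3]{LMRSW}, $\stk$ is the $\infty$-category of idempotent-complete stable
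modules over the $\infty$-category $\cK$ of perfect complexes of graded vector spaces. It is a
suboperad of $\Mod_\cK(\Cat_\infty)$, whose operations are the functors that are exact in each
variable. Take $\cR=\mathrm B\cK$. By Lemma~\ref{lem:linear}, it remains only to check
exactness.

The hom-categories of $\Int(\cC)$ are hom-categories of $\cC$. Composition is exact in each
variable by \eqref{eq:star}, since the right adjoint $\Tr^B$ is exact. The functor $-\otimes A$
is exact on hom-categories for $A\in\cC$ by \eqref{eq:action}. So is $-\otimes B^\vee$, because
by adjunction it is precomposition with a counit. Using the braiding and the interchange law,
the tensor product is exact in each variable. Finally, by duality, the extension of $F$ acts on
hom-categories as $F$ does.
\end{proof}

\section{Markov traces for Soergel bimodules}\label{sec:soergel}

The category $\Kbloc(\Sbim)$ itself does not have Markov traces. Partial traces of Soergel
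bimodules have infinite rank, and one of the Markov moves involves an $\mathrm{Ext}^1$. We
enlarge the hom-categories to allow for both.

\subsection{Derived Soergel bimodules}
Let $\cD$ be the full subcategory of $\Mod_{\Mod_k^\Z}(\PrL)$ on the derived categories of
graded $R_n$-modules, where $\deg x_i=2$. Its hom-categories are the derived
$\infty$-categories of graded bimodules. After enlarging the universe, it is a commutative
algebra in $\Cat[\stk]$. It contains the derived Morita category of polynomial algebras of
\cite[\S6.5]{LMRSW}. We write $\boxtimes$ for its tensor product, $\sh1$ for the upward grading
shift, and $[1]$ for the derived shift.

\begin{definition}
Let $\cA_0\subset\cD(R_0,R_0)$ consist of the complexes with finitely many nonzero homology
groups, each bounded below and finite-dimensional in every degree. Let
$\cA_n\subset\cD(R_n,R_n)$ be the full subcategory on the retracts of finite sums of objects
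$V\otimes_kM$, where $V\in\cA_0$ and $M$ is a Bott--Samelson bimodule.
\end{definition}

The objects $V\otimes_kM$ are closed under composition and $\boxtimes$. As in
\cite[\S\S6.1--6.2]{LMRSW}, they form a monoidal $(\infty,2)$-category $\cB$. This generates an
$\EE_1$-algebra $\cA$ in $\Cat[\addk]$, the additive analog of $\Cat[\stk]$. Its objects are the
natural numbers, we have $\cA(n,n)=\cA_n$, and all other hom-categories are zero. The monoidal
functors $\Sbim\to\cA\to\cD$ are \emph{faithful} in the sense of \cite{LMRSW}: they induce fully
faithful functors on hom-categories.

Recall that $\Kb$ is left adjoint to the forgetful functor from stable to additive
$\infty$-categories, and that $\Kbloc$ applies it to hom-categories. From now on we put
\[
\cC=\Kbloc(\cA).
\]
The functor $\Kb$ preserves full faithfulness, by its description through finite cell modules
in \cite[\S3.4]{LMRSW}. So $\Kbloc(\Sbim)\to\cC$ is faithful.

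\begin{warning}
The functor $\Kb$ treats $\cA_n$ as a merely additive $\infty$-category. The suspension
$\Sigma$ of $\Kb(\cA_n)$ is therefore different from $[1]$. The shifts $\sh1$, $[1]$ and
$\Sigma$ are the three gradings of HOMFLYPT homology.
\end{warning}

\begin{prop}\label{prop:Cbraided}
The monoidal functors $\Kbloc(\Sbim)\to\cC\to\cD$ refine to morphisms of $\EE_2$-algebras in
$\Cat[\stk]$. The resulting structure on $\Kbloc(\Sbim)$ over $\cD$ is that of \cite{LMRSW}.
\end{prop}

\begin{proof}
We use \cite[Thm.~8.2.1]{LMRSW}. It applies because $\cA\to\cD$ is faithful and $\cB$ generates
$\cA$ under sums, grading shifts and retracts. It identifies the space of $\EE_2$-structures on
$\cC$ over $\cD$ with the set of prebraidings on $h_1\cB\to h_1\cC$ over $h_1\cD$. Such a
prebraiding is a family of isomorphisms $m\boxtimes n\to n\boxtimes m$ in $h_1\cC$ that
satisfies the hexagon axioms, is natural for the morphisms of $h_1\cB$, and maps to the
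symmetry of $h_1\cD$.

Take the shifted Rouquier complexes of the cabled crossings. By
\cite[Thm.~2.5.2, Cor.~2.5.3]{LMRSW}, they satisfy the first and last conditions and are
natural for Bott--Samelson bimodules. Any $V\in\cA_0$ is an endomorphism of the monoidal unit,
and $V\boxtimes\id_n\simeq\id_n\boxtimes V$ in $\cA$. By the interchange law this commutes with
all endomorphisms of $n$. So naturality holds for all of $h_1\cB$, and $\cC\to\cD$ becomes a
morphism of $\EE_2$-algebras.

Put $\cC_0=\Kbloc(\Sbim)$. The braiding of $h_1\cC$ restricts to $h_1\cC_0$. By
\cite[Cor.~5.5.5]{LMRSW}, the faithful functor $\cC_0\to\cC$ is then $\EE_2$-monoidal in
$\Cattwo$. To make this linear, consider its adjunct, a morphism of $\EE_2$-algebras in
$\Cat[\addk]$ out of the linearization of $\cC_0$. Factor it as a morphism that is surjective on
objects and dominant on $1$-morphisms, followed by a faithful one
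\cite[Cor.~6.2.4, Thm.~B.3.1]{LMRSW}. By uniqueness of factorizations, the underlying
$\EE_1$-algebra of the middle term is $\cC_0$. Exactness is a property, so $\cC_0\to\cC$ is a
morphism of $\EE_2$-algebras in $\Cat[\stk]$. This structure on $\cC_0$ over $\cD$ has the same
prebraiding as that of \cite{LMRSW}. The two agree by \cite[Thm.~8.2.1]{LMRSW}.
\end{proof}

\subsection{Partial traces}
The calculation on two strands below is the one behind the Markov moves in \cite{KR,Kho,Hog}.
We repeat it because we need its splittings in the derived category of bimodules.

\begin{prop}\label{prop:markov}
The $\EE_2$-algebra $\cC$ has Markov traces, with
\begin{equation}\label{eq:theta}
\theta_1^+\simeq\Sigma^{-1}R_1\sh{-2},\qquad\theta_1^-\simeq R_1\sh{-2}[-1].
\end{equation}
The functor $\cC\to\cD$ satisfies the hypotheses of Theorem~\ref{thm:D}\textup{(2)}.
\end{prop}

\begin{proof}
Step 1: traces in $\cD$. The object $R_n$ is self-dual, with the diagonal bimodule as
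coevaluation. This bimodule is perfect over $R_n\otimes R_n$, so the coevaluation has a right
adjoint. As in Example~\ref{ex:duals}, $\cD$ satisfies (M1) and (M2). If $y,y'$ denote the left
and right actions of the last variable, the trace over one strand is
\[
\Tr(M)=\mathrm{fib}\big(y-y'\colon M\to M\sh{-2}\big).
\]
In particular $\Tr(R_1)=k[y]\oplus k[y]\sh{-2}[-1]$ lies in $\cA_0$.

Step 2: two strands. Write $R_2=k[x,y]$ and $\sB=R_2\otimes_{R_2^{S_2}}R_2$. With the
normalization of \cite[\S2.2]{LMRSW}, we have in $\Kb(\cA_2)$
\[
\beta_{1,1}=\mathrm{fib}(\mu\colon\sB\to R_2)\sh{-2},\qquad
\beta_{1,1}^{-1}=\mathrm{cofib}(\Delta\colon R_2\sh2\to\sB).
\]
Here $\mu$ is the multiplication and, up to sign, $\Delta(1)=y-x'$. Let
$O=k[x,y,x',y']/(x+y-x'-y')$. The bimodules $R_2$ and $\sB$ are resolved by
\[
O\sh2\xrightarrow{\,y-y'\,}O\qquad\text{and}\qquad
O\sh4\xrightarrow{\,(y-x')(y-y')\,}O .
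\]
On these resolutions $\mu$ has components $(y-x',1)$, and $\Delta$ has components $(1,y-x')$.

The element $y-y'$ is a nonzerodivisor on $O$, with quotient the $R_1$-bimodule
$P=k[y]\otimes_kR_1$. So $\Tr$ is computed by reducing the resolutions modulo $y-y'$ and
shifting by $\sh{-2}[-1]$. Both differentials become zero. Hence
\[
\Tr(R_2)=P\oplus P\sh{-2}[-1],\qquad\Tr(\sB)=P\sh2\oplus P\sh{-2}[-1],
\]
and $\Tr(\mu)=(y-x)\oplus1$ and $\Tr(\Delta)=1\oplus(y-x)$. Multiplication by $y-x$ on $P$ is a
split injection of $R_1$-bimodules with cokernel $R_1$. So $\Tr(\mu)$ and $\Tr(\Delta)$ are
inclusions of summands in $\cA_1$, with complements $R_1$ and $R_1\sh{-2}[-1]$.

Step 3: $\Tr$ sends $\cA_{n+1}$ to $\cA_n$. The functor $\Tr$ commutes with $V\otimes_k-$, with
sums and with retracts. So it suffices to treat the indecomposable Soergel bimodules $\sB_w$.
Each is a summand of the Bott--Samelson bimodule of any reduced expression of $w$ \cite{Soe}.
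Every $w\in S_{n+1}$ has a reduced expression in which $s_n$ occurs at most once. Up to shift,
it therefore suffices to treat
\[
M\boxtimes R_1\qquad\text{and}\qquad
(M'\boxtimes R_1)\circ(R_{n-1}\boxtimes\sB)\circ(M\boxtimes R_1)
\]
with $M,M'\in\Sbim_n$. By (M2) in $\cD$, their traces are $M\otimes_k\Tr(R_1)$ and
$M'\circ(R_{n-1}\boxtimes\Tr\sB)\circ M$. These lie in $\cA_n$ by Steps 1 and 2.

Step 4. Since $\cA\to\cD$ is faithful, the adjunctions and the equivalences of (M2) restrict
to $\cA$. The functor $\Kb$ preserves adjunctions, by its universal property. So $\cC$
satisfies (M1) for one strand, with trace $\Kb(\Tr)$. The maps in (M2), and the mates for
$\cC\to\cD$, are transformations between functors that are exact in each variable. They are
equivalences on the generators $\cA_n$, and hence everywhere. The case of several strands
follows by composing adjoints. Step 2 gives \eqref{eq:theta}, and Lemma~\ref{lem:cable} then
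gives (M3) for all objects.
\end{proof}

\subsection{Grothendieck groups}
The split Grothendieck ring of $\cA_0$ is $\Lambda=\Z((q))[a^{\pm1}]$, where $q$ and $a$ are the
classes of $k\sh1$ and $k[-1]$.

\begin{lemma}\label{lem:K0}
The inclusion $\Sbim_n\subset\cA_n$ induces an isomorphism
$\Lambda\otimes_{\Z[q^{\pm1}]}H_n\cong K_0(\Kb(\cA_n))$.
\end{lemma}

\begin{proof}
The category $\Kb(\cA_n)$ has a bounded weight structure with heart $\cA_n$
\cite[\S3.4]{LMRSW}. So its Grothendieck group is the split Grothendieck group of $\cA_n$
\cite[Thm.~5.3.1]{Bon}. The classes of the $\sB_w$ form a basis of $H_n$. It therefore suffices
to show that each object of $\cA_n$ is $\bigoplus_wV_w\otimes_k\sB_w$ for some $V_w\in\cA_0$
that are unique up to equivalence. Call such sums \emph{standard}.

A standard object is a sum of the compact objects $\sB_w\sh i[l]$, with finite multiplicities,
with $l$ bounded and $i$ bounded below. By Soergel's hom formula and \cite{EW}, each of these
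has endomorphism ring $k$. Moreover, a nonzero map $\sB_v\sh i[l]\to\sB_w\sh{i'}[l']$ between
distinct ones forces $l'>l$, or $l'=l$ and $i'<i$. So maps between standard objects are block
triangular, and passing to the diagonal blocks, $f\mapsto\bar f$, respects composition. This
gives uniqueness.

If $\bar f$ is invertible, then so is $f$. Indeed, each homology group has an exhaustive
filtration by the finite sums with $i\le i_0$, and $f$ is invertible on each of these. Now let
$e$ be an idempotent of a standard object. The map $f=\bar ee+(1-\bar e)(1-e)$ satisfies
$\bar f=1$ and $fe=\bar ef$. So $e$ is conjugate to $\bar e$, whose image is standard.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}
Using Propositions~\ref{prop:Cbraided} and~\ref{prop:markov}, we define
\[
\Sk=\Int(\cC),\qquad\iota\colon\Kbloc(\Sbim)\to\cC\xrightarrow{\,j\,}\Sk.
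\]
Parts (1)--(3) follow from Theorem~\ref{thm:D}. The hom-category from
$X^{m}(X^\vee)^{n}$ to $X^{m'}(X^\vee)^{n'}$ is $\Kb(\cA_{m+n'})$ if $m-n=m'-n'$, and it is
zero otherwise.

To prove the remaining parts we identify the caps. For $p\colon XX^\vee\to\one$, consider the
two kinks
\[
\kappa^\pm(p)=Xp\circ\beta_{X,X}^{\pm1}X^\vee\circ X\coev\colon X\to X.
\]
Let $\capp\colon XX^\vee\to\one$ be the evaluation precomposed with $\beta_{X^\vee,X}^{-1}$. It
is a duality pairing, and $\kappa^-(\capp)\simeq\id_X$ by naturality of the braiding. Every $p$
has the form $\capp\circ sX^\vee$ for some $s\colon X\to X$, and then
$\kappa^\pm(p)\simeq\kappa^\pm(\capp)\circ s$. By \eqref{eq:traceformula} we have
$\kappa^\pm(\coev^R)\simeq\theta_1^\pm$. So \eqref{eq:theta} gives
\begin{equation}\label{eq:cap}
\capp\simeq\coev^R\sh2[1],\qquad\kappa^+(\capp)\simeq\Sigma^{-1}\id_X[1].
\end{equation}
Here the shifts denote tensoring with invertible endomorphisms of $\one$.

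\begin{proof}[Proof of \textup{(4)}]
Adjoin to $\Lambda$ an element $t$ with $t^2=-q^2a^{-1}$. Over this ring, $\OS$ is the category
of oriented ribbon tangles modulo three relations. The positive crossing $T$ satisfies
$T-T^{-1}=q-q^{-1}$, the positive twist is $t$, and the circle is $(t-t^{-1})/(q-q^{-1})$. The
endomorphism algebra of $n$ upward strands is the Hecke algebra \cite{Tur,Bru}.

In $K_0(\Sk)\otimes_\Lambda\Lambda[t]$, rescale the braiding of objects of degrees $d$ and $d'$
by $q^{dd'}$, where $X^m(X^\vee)^n$ has degree $m-n$. The braiding of $X$ becomes the class $T$
of the unshifted Rouquier complex, which satisfies the first relation. By \eqref{eq:theta} and
the value of $\Tr(R_1)$,
\[
\Tr(T)=-q^{-1},\qquad\Tr(T^{-1})=aq^{-3},\qquad\Tr(1)=\frac{1+aq^{-2}}{1-q^2}.
\]
By \eqref{eq:cap}, $-qt\,[\coev^R]$ is a duality pairing. Its two kinks are $t^{\pm1}$, and its
circle has the required value. As the kinks are mutually inverse, these data define a braided
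functor on oriented ribbon tangles \cite{Tur,JS}, and it factors through $\OS$. It is
essentially surjective by (1). It is bijective on the endomorphisms of $X^n$ by
Lemma~\ref{lem:K0}, and hence on all hom-spaces by duality.
\end{proof}

\begin{proof}[Proof of \textup{(5)}]
Let $b$ be a braid on $n$ strands. Its value in $\Sk$ is its Rouquier complex $F(b)$, up to a
grading shift. Close it using $\coev$ and $\capp$. By \eqref{eq:traceformula} and
\eqref{eq:cap}, closing is the functor $\Kb(\cA_n)\to\Kb(\cA_0)$ induced by
\[
M\longmapsto\Tr^n(M)\sh{2n}[n]\simeq M\otimes^L_{R_n\otimes R_n}R_n .
\]
Taking homology is an additive functor from $\cA_0$ to bigraded vector spaces. It induces a
functor $\pi$ from $\Kb(\cA_0)$ to complexes of bigraded vector spaces. So $\pi$ sends the
closure of $F(b)$ to the complex obtained by applying Hochschild homology to each term of
$F(b)$. By \cite{Kho}, its homology is the triply graded homology of the closed braid, up to
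an overall shift.
\end{proof}

\subsection{Homotopy-coherent link homology}\label{sec:links}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The main theorem of \cite{AF} states the following. For an $\EE_2$-monoidal
$(\infty,1)$-category with duals, evaluation at the point identifies the space of
$\EE_2$-monoidal functors from $\mathrm{Bord}_1^{\mathrm{fr}}(\R^2)$ with the space of objects.
Applying this to the $(\infty,1)$-category underlying $\Sk$ gives $Z$ and its uniqueness. The
endomorphisms of the empty set form the space of framed links, and $\pi\circ Z$ is the required
functor on this space.

A framing determines an orientation, and every oriented link is isotopic to a closed braid.
For one framing of a closed braid, the value is computed by Theorem~\ref{thm:A}(5). The
framings of an oriented component form, up to homotopy, a torsor over $\pi_2(S^2)=\Z$. A
generator acts by inserting the kink $\kappa^+(\capp)$, because the crossing change from the
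trivial kink $\kappa^-(\capp)$ sweeps the Gauss map once over $S^2$. By \eqref{eq:cap}, this
changes $Z$ by an overall shift.
\end{proof}

\subsection{Dualizability}\label{sec:dualizable}
The argument below follows the one for rigid braided tensor categories in \cite{BJS}.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Put $\cV=\stk$. Enriched presheaves define a symmetric monoidal functor
$\Cat[\cV]\to\Mod_\cV(\PrL)$ \cite{Hin,RZ}. Let $\cP$ be the image of $\Sk$. Let
$\cP_0=\cP\otimes\cP^{\mathrm{rev}}$ be its enveloping algebra, and let
$\cP_1=\cP\otimes_{\cP_0}\cP$ be its factorization homology over the annulus. Both act on $\cP$.
By \cite[\S2]{BJSS}, $\cP$ is $3$-dualizable if and only if it is dualizable as a module over
each of $\cV$, $\cP_0$ and $\cP_1$. Over $\cV$, its dual is the category of presheaves on
$\Sk^\op$.

For $l=0,1$, let $\alpha_l\colon\cP_l\to\cP$ be the action on the unit. We claim that its right
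adjoint $\alpha_l^R$ is conservative, preserves colimits and is $\cP_l$-linear. Given this,
\cite[Prop.~4.8.5.8]{HA} identifies $\cP$ with the modules over an algebra in $\cP_l$. Such a
$\cP_l$-module is dualizable \cite[Rem.~4.8.4.8]{HA}.

The functor $\alpha_0^R$ is restriction along the surjective functor
$\Sk\otimes\Sk\to\Sk$. So it is conservative, preserves colimits and is $\cV$-linear. The right
adjoint of a linear functor commutes with the action of dualizable objects. By
Theorem~\ref{thm:A}(1), these generate $\cP_0$ under colimits and the action of $\cV$. This
proves the claim for $l=0$.

The inclusion of a radial strip into the annulus gives a monoidal functor
$\nu\colon\cP\to\cP_1$. It is the base change $\cP\otimes_{\cP_0}\alpha_0$. By the case $l=0$,
its right adjoint $\nu^R$ preserves colimits and is $\cV$-linear. The image of $\nu$ generates
$\cP_1$ under colimits. So $\nu^R$ is conservative, and $\cP_1$ is generated by dualizable
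objects. Finally, $\alpha_1\nu$ is an equivalence, and hence so is $\nu^R\alpha_1^R$. It follows
that $\alpha_1^R$ is conservative, preserves colimits and is $\cV$-linear. It is
$\cP_1$-linear by the same argument as before.
\end{proof}

\begin{thebibliography}{LMRSW}
\bibitem[Abe]{Abe} M.~Abel, \emph{HOMFLY-PT homology for general link diagrams and braidlike
isotopy}, Algebr. Geom. Topol. 17 (2017).
\bibitem[AF]{AF} D.~Ayala and J.~Francis, \emph{The tangle hypothesis: dimension 1},
arXiv:2410.23965.
\bibitem[BC]{BC} W.~Ballinger and L.~Conners, \emph{HOMFLY homology for oriented tangles},
arXiv:2611.09367.
\bibitem[Bon]{Bon} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations,
spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
\bibitem[BM]{BM} M.~Borodzik and M.~Malashchuk, \emph{Non-determinacy of HOMFLY-PT homology for
diagrams}, arXiv:2607.20256.
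\bibitem[BJS]{BJS} A.~Brochier, D.~Jordan and N.~Snyder, \emph{On dualizability of braided tensor
categories}, Compos. Math. 157 (2021).
\bibitem[BJSS]{BJSS} A.~Brochier, D.~Jordan, P.~Safronov and N.~Snyder, \emph{Invertible braided
tensor categories}, Algebr. Geom. Topol. 21 (2021).
\bibitem[Bru]{Bru} J.~Brundan, \emph{Representations of the oriented skein category},
arXiv:1712.08953.
\bibitem[EW]{EW} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules},
Ann. of Math. 180 (2014).
\bibitem[EGK]{EGK} D.~G.~Evans, R.~Gohm and C.~K\"ostler, \emph{Semi-cosimplicial objects and
spreadability}, Rocky Mountain J. Math. 47 (2017).
\bibitem[GH]{GH} D.~Gepner and R.~Haugseng, \emph{Enriched $\infty$-categories via non-symmetric
$\infty$-operads}, Adv. Math. 279 (2015).
\bibitem[Har]{Har} Y.~Harpaz, \emph{Quasi-unital $\infty$-categories}, Algebr. Geom. Topol. 15
(2015).
\bibitem[Hau]{Hau} R.~Haugseng, \emph{Segal spaces, spans, and semicategories}, Proc. Amer. Math.
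Soc. 149 (2021); arXiv:1901.08264.
\bibitem[HM]{HM} C.~Heyer and L.~Mann, \emph{6-functor formalisms and smooth representations},
preprint (2024).
\bibitem[Hin]{Hin} V.~Hinich, \emph{Colimits in enriched $\infty$-categories and Day convolution},
Theory Appl. Categ. 39 (2023).
\bibitem[Hog]{Hog} M.~Hogancamp, \emph{Categorified Young symmetrizers and stable homology of
torus links}, Geom. Topol. 22 (2018).
\bibitem[JS]{JS} A.~Joyal and R.~Street, \emph{Tortile Yang--Baxter operators in tensor
categories}, J. Pure Appl. Algebra 71 (1991).
\bibitem[JSV]{JSV} A.~Joyal, R.~Street and D.~Verity, \emph{Traced monoidal categories},
Math. Proc. Cambridge Philos. Soc. 119 (1996).
\bibitem[Kho]{Kho} M.~Khovanov, \emph{Triply-graded link homology and Hochschild homology of
Soergel bimodules}, Internat. J. Math. 18 (2007).
\bibitem[KR]{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology II},
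Geom. Topol. 12 (2008).
\bibitem[LMRSW]{LMRSW} Y.~L.~Liu, A.~Mazel-Gee, D.~Reutter, C.~Stroppel and P.~Wedrich,
\emph{A braided monoidal $(\infty,2)$-category of Soergel bimodules}, arXiv:2401.02956.
\bibitem[HTT]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.
\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem[Lur]{Lur} J.~Lurie, \emph{On the classification of topological field theories},
arXiv:0905.0465.
\bibitem[RZ]{RZ} D.~Reutter and M.~Zetto, \emph{Enriched $\infty$-categories as marked module
categories}, preprint (2025).
\bibitem[Soe]{Soe} W.~Soergel, \emph{Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln \"uber
Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[SW]{SW} C.~Stroppel and P.~Wedrich, \emph{Braiding on type A Soergel bimodules:
semistrictness and naturality}, preprint (2024).
\bibitem[Tur]{Tur} V.~Turaev, \emph{Operator invariants of tangles, and $R$-matrices},
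Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).
\end{thebibliography}

\end{document}
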